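# Near-Optimal Seeding in Planar Supply Chain Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The leader of a traceability initiative wants the cheapest set of early adopters whose influence reaches a whole supply chain network. Blaettchen, Calmon, and Hall solve this problem efficiently when the network has small treewidth. We study planar networks, whose treewidth is unbounded, in the regime where a firm adopts only after all partners it depends on have adopted. This is the weighted directed feedback vertex set problem on planar graphs, for which the best ratio known to us is 2.4. We give a $(1+\varepsilon)$-approximation in quasi-polynomial time for every $\varepsilon>0$. The method gives the same guarantee on planar graphs for strongly connected Steiner subgraph, node-weighted Steiner tree, and directed Steiner tree. For the last of these, the previous guarantee was logarithmic.

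## 1. Introduction

A manufacturer can certify the origin of a product only if the suppliers of its inputs can do the same. The value of a traceability technology to one firm therefore depends on adoption by others, and diffusion stalls when firms wait for each other. An initiative leader breaks these deadlocks by paying a *seed set* of firms to adopt first.

Blaettchen et al. (2023) formalize this decision as $MIN$-$SCTM$. They show that it is hard to approximate in general and give exact algorithms that are exponential in the treewidth of the network. They also ask what other structure can be exploited. Planarity is a natural candidate, as it models networks laid out along roads, waterways, or pipelines. A planar network with $n$ nodes can have treewidth of order $\sqrt n$, so the exact algorithms take exponential time on it. This raises two questions: *(i) Can near-optimal seed sets be computed on planar networks?* and *(ii) How much must the plans for different regions know about each other?*

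We answer both for *unanimous* networks, in which a firm adopts once all chains it benefits from can be made traceable. Section 3 defines these networks and turns seeding into a connectivity problem, and Section 4 places the problem in context. Section 5 answers *(i)* with a quasi-polynomial approximation scheme. The scheme rests on an answer to *(ii)*: every solution can be split, at negligible extra cost, into two regional solutions that interact through polylogarithmically many vertices. Section 6 applies the method to the selection of helper firms, which is a directed Steiner tree problem. All proofs are in the appendices.

Two limits should be stated plainly. We do not settle planar $MIN$-$SCTM$ with arbitrary benefits and adoption costs. Also, the running times are quasi-polynomial and far from practical.

## 2. Literature Review

**Seed selection.** Seeding with known thresholds is hard to approximate in general (Chen 2009) and tractable at bounded treewidth (Ben-Zwi et al. 2011, Blaettchen et al. 2023). Its unanimous case is directed feedback vertex set (DFVS), which is the starting point of the NP-hardness proof of Blaettchen et al.

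**Planar networks.** For planar DFVS, Goemans and Williamson (1998) obtained a constant ratio, and Berman and Yaroslavtsev (2012) obtained 2.4. The latter ratio also holds for planar node-weighted Steiner tree. Friggstad and Mousavi (2023) gave an $O(\log k)$-approximation for planar directed Steiner tree with $k$ terminals. Approximation schemes are known for undirected relatives of these problems: edge-weighted Steiner tree (Borradaile et al. 2009) and weighted feedback vertex set (Cohen-Addad et al. 2016). We know of none for the directed problems.

**Techniques.** We borrow several ideas.

- Separators made of shortest paths go back to Lipton and Tarjan (1979) and Thorup (2004). Friggstad and Mousavi buy such separators, at a cost comparable to the optimum in each round of their recursion.
- Guessing a separator that damages little of an unknown optimum is due to Adamaszek and Wiese (2013). Marx and Pilipczuk (2015) introduced Voronoi separators in planar graphs, and Pilipczuk et al. (2018) combined them with sampling. Our Lemma 1 is a variant of their separator.
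- Shifted distances are used for graph decomposition by Miller et al. (2013).
- Passing the output of one recursive call to the next follows Chekuri and Pál (2005).

The new ingredient is a choice of shifts, taken from an ear decomposition of the unknown optimum. It produces cheap directed paths that the optimum may cross arbitrarily often without harm.

## 3. The Model

### 3.1. Model Description

**Parameters and activation.** We use the model of Blaettchen et al. (2023). There are firms $i$ and supply chains $e_j$, each a set of at least two firms. Firm $i$ has an adoption cost $c_i>0$, a seeding cost $w_i\ge0$, and a benefit $r_{ji}\ge 0$ from each chain containing it. Chain $j$ has a threshold $\theta_j$.

An inactive firm $i$ adopts once the benefits $r_{ji}$ from its chains with at least $\theta_j-1$ active members sum to at least $c_i$. $MIN$-$SCTM$ asks for the cheapest seed set $S_0$ that eventually activates all firms. The *auxiliary graph* joins each chain to its members.

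**Definition 1.** A network is *unanimous* if $\theta_j=|e_j|$ for all $j$ and $c_i=\sum_{j:\,i\in e_j}r_{ji}$ for all $i$. It is a *planar unanimous network* if, in addition, its auxiliary graph is planar and each chain has at most three firms or benefits exactly one member.

A chain with one beneficiary models an assembler that needs all its inputs to be traceable. Smaller chains may distribute benefits arbitrarily.

### 3.2. The Influence Graph

The *influence graph* $G$ is a directed graph with a vertex for each firm. For a chain $j$ of at most three firms, it has an arc $(i',i)$ for all distinct members $i',i$ with $r_{ji}>0$. For a larger chain, it has an extra vertex that cannot be seeded. This vertex has an arc to the beneficiary and arcs from all other members.

**Proposition 1.** *The influence graph of a planar unanimous network is planar. A seed set $S_0$ activates all firms if and only if $G-S_0$ is acyclic.*

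### 3.3. The Dual Network

For a digraph $D$ and a vertex set $F$, let $D[F]$ be the induced subgraph, and let $w(F)$ be the total cost of $F$.

**Definition 2.** An instance of *planar strongly connected Steiner subgraph* (SCSS) is a planar digraph $D$ with nonnegative rational vertex costs $w$ and a nonempty set $T$ of terminals. The goal is a cheapest $F\supseteq T$ such that $D[F]$ is strongly connected.

Arc costs are covered by subdividing arcs. The next construction is the vertex version of the classical duality between directed cycles and directed cuts.

Treat each weakly connected component of $G$ separately, and fix a drawing. The *dual network* $D$ consists of:

- a terminal of cost zero for each face of $G$;
- for each arc of $G$, an arc from the face on its left to the face on its right;
- for each firm $i$, a vertex of cost $w_i$, joined in both directions to every face incident with $i$.

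**Proposition 2.** *The dual network is planar. The graph $G-S_0$ is acyclic if and only if $D[T\cup S_0]$ is strongly connected.*

## 4. Computational Complexity

**Proposition 3.** *$MIN$-$SCTM$ on planar unanimous networks contains weighted DFVS on planar digraphs. It is NP-hard even with unit seeding costs.*

An exact polynomial-time algorithm is therefore unlikely. Planarity is also essential to what follows. On general digraphs, DFVS has no constant-factor approximation under the Unique Games Conjecture (Svensson 2013), and a recent preprint establishes this under $P\ne NP$ alone (OpenAI 2026).

## 5. An Approximation Scheme

**Theorem 1.** *For every $\varepsilon\in(0,1]$, a deterministic algorithm computes a $(1+\varepsilon)$-approximate solution of any feasible $n$-vertex instance of planar SCSS. It uses $n^{O(\log^{17}n/\varepsilon^5)}$ arithmetic operations.*

Propositions 1–3 then give the seeding result.

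**Corollary 1.** *$MIN$-$SCTM$ on planar unanimous networks and weighted DFVS on planar digraphs can be approximated within $1+\varepsilon$ in quasi-polynomial time, for every fixed $\varepsilon>0$.*

Assume $n\ge3$. For a sufficiently large absolute constant $c$, set

$$h=\lceil\log_{3/2}n\rceil,\qquad \delta=\frac{\varepsilon}{2h},\qquad u=\Big\lceil \frac{c\,h\ln n}{\delta}\Big\rceil,$$

$$s=u^2,\qquad B=u^3,\qquad M=u^5,\qquad \ell=(2h+1)M.$$

### 5.1. Regional Subproblems

Fix one terminal $o$ as the *root*. A *subproblem* $(T,Z,R)$ on $D$ consists of a terminal set $T$, a set $Z\ni o$ of *marks*, and a set $R\subseteq Z\times Z$ of *links*. Marks have already been paid for. Links are free arcs that stand for connections provided elsewhere, and they need not respect planarity.

A *solution* is a set $F\supseteq T\cup Z$ such that $D[F]$ together with $R$ is strongly connected. Its cost is $w(F\setminus Z)$. The original instance is $(T,\{o\},\emptyset)$, up to the fixed cost of $o$.

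### 5.2. Standard Paths and Admissible Cuts

Extend the underlying simple graph of $D$ to a triangulation $D^\triangle$. Given a mark set $Z'$, let $w'$ be zero on $Z'$ and equal to $w$ elsewhere. The cost of a path is the total $w'$-cost of its vertices, and $d(a,b)$ is the least cost of a directed path from $a$ to $b$ in $D$.

By a fixed rule, choose for each vertex a tree of cheapest paths out of it and a tree of cheapest paths into it. Also choose a rooted spanning tree of $D^\triangle$. In a rooted forest, a *root path* is the path between a vertex and its root. A *standard path* is a subpath of a root path in one of the chosen trees. There are at most $(2n+1)n^2$ standard paths.

**Lemma 1.** *Let $\Phi_1,\dots,\Phi_5$ be rooted forests in $D^\triangle$ that together cover all vertices and have $\sigma$ roots in total. For every vertex set $T$, there are $O(\sqrt\sigma)$ paths with the following properties.*

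1. *Each is a subpath of a root path of some $\Phi_i$ and contains no vertex of $\Phi_1,\dots,\Phi_{i-1}$.*
2. *After their vertices are deleted, every component of $D^\triangle$ contains at most $|T|/2$ vertices of $T$.*

Choose an absolute constant $c_0$ so that Lemma 1 gives at most $c_0u$ paths whenever $\sigma\le4s+1$. An *admissible cut* is a union $C$ of at most $c_0u$ standard paths such that each component of $D^\triangle-C$ contains at most $|T|/2$ terminals.

For $|T|\ge2$, regard the components of $D^\triangle-C$ and the individual terminals in $C$ as items. A fixed rule divides the items into two groups, each with at most $2|T|/3$ terminals. If some item holds at least a third of the terminals, it forms the first group. Otherwise, items are added to the first group until it holds at least a third. Let $T_i$ be the terminals of group $i$, and let $V_i$ be the union of its components. No arc joins $V_1$ and $V_2$.

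### 5.3. Splitting a Solution

For $F\supseteq Z'$, let $\rho(F)$ be the set of ordered pairs of marks joined by a directed path in $D[F]$.

**Theorem 2.** *Let $X$ be a solution of $(T,Z,R)$, where $|T|\ge2$ and $|Z|+2M\le\ell$. There are a set $Z'\supseteq Z$ with $|Z'\setminus Z|\le2M$, an admissible cut for $Z'$, and sets $X_1,X_2$ such that:*

*(a) $T_i\cup Z'\subseteq X_i$, and every vertex of $X_i$ lies on a walk in $D[X_i]$ that starts and ends in $Z'$;*

*(b) the digraph on $Z'$ with arcs $R\cup\rho(X_1)\cup\rho(X_2)$ is strongly connected;*

*(c) $w(Z'\setminus Z)+w(X_1\setminus Z')+w(X_2\setminus Z')\le(1+\delta)\,w(X\setminus Z)$.*

The obstacle is that $X$ may cross a cut very many times. Buying a directed path of the cut does not remove these crossings, because $X$ may be making progress against the direction of that path.

To get around this, we order the connections of $X$ by an ear decomposition. We then choose the paths of the cut so that almost every connection they meet comes later in this order than the marks to which the path is attached. Such a connection can stop at the cut and restart from it. The few remaining connections are paid for twice.

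### 5.4. The Algorithm

**Algorithm 1.** $\mathrm{Solve}(T,Z,R)$

1. If the subproblem has no solution, report failure. If $|T|\le1$, solve it exactly.
2. Enumerate all $Z'\supseteq Z$ with $|Z'\setminus Z|\le2M$, all admissible cuts for $Z'$, and all $R_2\subseteq Z'\times Z'$ with $|R_2|\le2|Z'|$. For each choice:
   - compute $F_1=\mathrm{Solve}(T_1,Z',R\cup R_2)$;
   - compute $F_2=\mathrm{Solve}(T_2,Z',R\cup\rho(F_1))$;
   - if both calls succeed, record $F_1\cup F_2$.
3. Return the cheapest recorded set.

The second call uses the connections actually provided by $F_1$. This prevents the two regions from each relying on a connection that neither builds.

## 6. Helper Firms and Directed Steiner Trees

Blaettchen et al. (2023) observe that some seeds act as *helpers*, whose role is to carry diffusion onward. Consider a lead firm that has already adopted and wants to reach a set of target firms. Each chain consists of a sender, a receiver, and an intermediary that belongs to no other chain. The receiver adopts once the other two have adopted. Intermediaries receive no benefit and are the only firms that can be seeded.

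Choosing the cheapest helpers is then *directed Steiner tree*: find a cheapest subgraph in which all terminals are reachable from a root.

**Theorem 3.** *Directed Steiner tree on planar digraphs, with costs on arcs or vertices, can be approximated within $1+\varepsilon$ in the time stated in Theorem 1. The same holds for node-weighted Steiner tree on undirected planar graphs.*

## 7. Conclusion

Small treewidth is not necessary for near-optimal seeding. In planar unanimous networks, a solution splits into regional plans that share few vertices, and this yields an approximation scheme. In particular, planar DFVS, SCSS, and directed Steiner tree are not APX-hard unless $NP\subseteq DTIME(n^{\mathrm{polylog}\,n})$.

Two questions remain open. The first is whether the running time can be made polynomial. The second is whether a comparable guarantee holds on planar networks with arbitrary benefits. Our proof uses the fact that a purchased path provides a connection without support from its surroundings, which can fail for general adoption rules.

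## Appendix A. Results on the Model

*Proof of Proposition 1.* In a drawing of the auxiliary graph, the arcs of a chain with at most three firms can be drawn alongside the star representing that chain. Larger chains keep their star. Hence $G$ is planar.

An unseeded firm adopts exactly when all other members of every chain benefiting it are active. If a directed cycle avoids $S_0$, none of its firms can be the first among them to adopt. If $G-S_0$ is acyclic, induction along a topological order shows that every firm adopts. ∎

*Proof of Proposition 2.* Each firm–face connection can be drawn in a corner of the face, and each dual arc across its primal arc. Thus $D$ is planar.

Suppose $G-S_0$ has a directed cycle. The only arcs of $D[T\cup S_0]$ between its inside and its outside are the duals of its arcs. They all point the same way, so $D[T\cup S_0]$ is not strongly connected.

Conversely, suppose no arc of $D[T\cup S_0]$ enters some nonempty proper vertex subset $U$. A firm in $S_0$ and its incident faces are all in $U$ or all outside it. Hence $U$ contains some faces but not all.

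Consider the arcs of $G$ with a face of $U$ on exactly one side. They form a nonempty set, avoid $S_0$, and all have $U$ on their left. Around any vertex, they alternate between entering and leaving. They therefore contain a directed cycle of $G-S_0$. ∎

*Proof of Proposition 3.* Vertices with loops must be selected and can be removed. Then repeatedly remove vertices without entering arcs. Turn each remaining arc into a two-firm chain with benefit one for its head and zero for its tail, and let $c_i$ be the in-degree of $i$. The influence graph is the remaining digraph.

Replacing each edge of a planar graph by two opposite arcs expresses planar vertex cover, which is NP-hard (Garey et al. 1976). ∎

## Appendix B. Proof of Lemma 1

We use two standard facts. A planar graph on $q$ vertices has treewidth $O(\sqrt q)$, a consequence of Lipton and Tarjan (1979). A vertex-weighted graph of treewidth $t$ has a set of at most $t+1$ vertices whose deletion leaves components of at most half the total weight (Robertson and Seymour 1986).

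Give each vertex its parent in the first forest containing it. If it is a root there, keep it as a root. The index of the first containing forest never increases along parents. We thus obtain a spanning forest $\Phi$ with $\sigma'\le\sigma$ trees, and each of its root paths splits into at most five paths with property 1. It suffices to find $O(\sqrt\sigma)$ root paths of $\Phi$ with property 2.

Let $\Gamma$ have the faces of $D^\triangle$ as vertices, adjacent across the edges outside $\Phi$. It is planar, and it is connected because $\Phi$ is acyclic. It has $2n-4$ vertices and $2n-6+\sigma'$ edges, so its cycle rank is $\sigma'-1$. Repeatedly deleting leaves and suppressing vertices of degree two leaves $O(\sigma)$ vertices. Hence $\Gamma$ has treewidth $O(\sqrt\sigma)$.

Assign each vertex of $T$ to an incident face. Choose a set $Y$ of $O(\sqrt\sigma)$ faces such that each component of $\Gamma-Y$ is assigned at most $|T|/2$ of them. Delete the root paths of all corners of faces in $Y$.

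If $v$ survives, no face of $Y$ touches the subtree of $\Phi$ rooted at $v$. Walking around this subtree visits all faces touching it. The walk crosses only edges outside $\Phi$, apart from one crossing of the parent edge of $v$ if there is one. All faces at $v$ therefore lie in one component of $\Gamma-Y$.

Adjacent surviving vertices share a face. Each surviving component thus corresponds to a single component of $\Gamma-Y$, which proves property 2. ∎

## Appendix C. Proof of Theorem 2

Put $W=w(X\setminus Z)$ and $\Delta=W/M$.

### C.1. Marks and Pieces

In $D[X]$ together with $R$, choose a spanning arborescence $A^+$ directed away from $o$ and one, $A^-$, directed toward $o$.

Process $A^+$ from the leaves upward. The *load* of a vertex outside $Z$ is its cost plus the loads of its unmarked children. Mark the vertex if its load exceeds $\Delta$. The loads of newly marked vertices count disjoint subsets of $X\setminus Z$, so at most $M$ vertices are marked.

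Do the same independently for $A^-$. Let $Z'$ consist of $Z$ and both sets of new marks. Then $Z'\subseteq X$, $|Z'\setminus Z|\le 2M$, and $|Z'|\le\ell$. From now on, costs and distances refer to $w'$.

Each component of $A^+-Z'$ costs at most $\Delta$ and hangs from a mark. Its arcs, including the one from that mark, belong to $D$, since links join marks only. Merge components hanging from the same mark as long as the merged cost is at most $\Delta$. Call the resulting sets *out-pieces*.

At most one out-piece per mark costs $\Delta/2$ or less, so there are at most $\ell+2M$ out-pieces. Define *in-pieces* from $A^-$ in the same way. Every vertex of $X\setminus Z'$ is reachable from a mark through its out-piece and reaches a mark through its in-piece.

### C.2. Ears

Form a digraph $H$ on $Z'$. Its arcs are the links in $R$ and the pairs joined in $D[X]$ by a path of cost at most $\Delta$. For each arc that is not a link, fix such a path and call it a *strand*. Cutting $A^+$ and $A^-$ at the marks shows that $H$ is strongly connected.

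Hence $Z'$ can be built from $\{o\}$ by a sequence of *ears*. An ear is a directed path or cycle $z_0,\dots,z_t$ in $H$, with $t\ge2$, whose ends are already present and whose interior vertices are new. The ears have at most $2|Z'|$ arcs in total. Discard all other arcs and their strands.

Call a pair $(a,b)\ne(0,t)$ a *shortcut* of an ear if

$$b-a\ge B\qquad\text{and}\qquad d(z_a,z_b)\le(s+1)\Delta.$$

Process each original ear as follows. While it has a shortcut, choose one with $b-a$ smallest. Replace the segment $z_a,\dots,z_b$ by a single *purchased arc*, represented by a cheapest path in $D$. Insert the removed segment as a new ear immediately after the current one.

The result is still a sequence of ears. The new ear has no shortcut, by minimality, and the current ear loses at least $B-1$ arcs. The process therefore ends with no shortcuts in any ear and with at most $2\ell/(B-1)$ purchased arcs. Purchased arcs are not strands.

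We use two orders on the strands. Both list the ears in their final order. The *forward order* lists the strands within an ear from first to last. The *backward order* lists them from last to first.

### C.3. The Sample

Call the strands, out-pieces, and in-pieces *objects*. There are at most $2\ell+2(\ell+2M)\le8\ell$ objects. For every standard path $P$, consider these families:

- the out-pieces meeting $P$;
- the in-pieces meeting $P$;
- for each initial segment of either order, the strands in that segment meeting $P$.

There are at most $2n$ strands, so there are at most $(2n+1)n^2(4n+2)<n^8$ families. Put

$$\kappa=\frac{64\,\ell\ln n}{s}.$$

Drawing $s$ objects independently and uniformly misses a given family of size at least $\kappa$ with probability at most $e^{-\kappa s/(8\ell)}=n^{-8}$. We can thus fix at most $s$ *sampled* objects with the following property:

> **(S)** Every listed family with no sampled member has fewer than $\kappa$ members.

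### C.4. The Cut

We use the following Voronoi construction. Given sites $p_1,p_2,\dots$ and shifts $a_1,a_2,\dots$, the *owner* of $x$ is the least index $i$ minimizing $a_i+d(p_i,x)$. The path of $x$ is its root path in the chosen tree of cheapest paths out of $p_i$.

Every vertex on this path has the same owner. Indeed, an index that beats $i$ at such a vertex also beats it at $x$, by following the rest of the path. Consequently, the paths of any set of vertices at finite distance from the sites form a forest rooted at sites. The same holds with directions reversed.

**Forward and backward paths.** List the sampled strands as $J_1,J_2,\dots$ in forward order. Use the tail of $J_i$ as site $p_i$, with shift $i\Delta$. This defines a *forward owner* $J^+(x)$ and a *forward path* from its tail to $x$.

Similarly, list the sampled strands in backward order and use their heads as sites, again with shifts $i\Delta$. This defines a *backward owner* $J^-(x)$ and a *backward path* from $x$ to its head.

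Let $\Lambda$ be the set of vertices on sampled strands. For $x\in\Lambda$, the minimum shifted distance in either direction is at most $(s+1)\Delta$. Both paths of $x$ therefore cost at most $s\Delta$.

Call $x\in\Lambda$ of *forward type* if the ear of $J^+(x)$ is no earlier than the ear of $J^-(x)$. Otherwise call it of *backward type*.

**Claim.** *If $x$ is of forward type, its forward path meets at most $\kappa+B$ strands belonging to the ear of $J^+(x)$ or to earlier ears. The symmetric statement holds for backward type, the backward path, and $J^-(x)$.*

*Proof.* Write $J^+(x)=J_i$. Suppose a sampled strand $J_{i'}$ with $i'<i$ meets the forward path. Following that strand and then the path gives

$$i'\Delta+d(p_{i'},x)\le i'\Delta+\Delta+d(p_i,x)\le i\Delta+d(p_i,x).$$

This contradicts the choice of owner. By (S), fewer than $\kappa$ strands preceding $J_i$ in forward order meet the path.

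It remains to count $J_i$ and the later strands on its ear $z_0,\dots,z_t$. Let $J_i$ have tail $z_a$. If a strand with head $z_b$, $b>a$, meets the path, then $d(z_a,z_b)\le s\Delta+\Delta$. The ear has no shortcut, so $b-a<B$ or $(a,b)=(0,t)$. This leaves at most $B$ strands.

Reversing all arcs and using the backward order proves the second statement. ∎

**Five forests.** Define:

- $\Phi_1$: the forward paths of the forward-type vertices of $\Lambda$;
- $\Phi_2$: the backward paths of the backward-type vertices of $\Lambda$;
- $\Phi_3$: the Voronoi paths to all vertices of sampled out-pieces, using the marks of these pieces as sites and zero shifts;
- $\Phi_4$: the same construction for sampled in-pieces, with directions reversed;
- $\Phi_5$: the chosen spanning tree of $D^\triangle$.

The first two forests together cover all sampled strands. The next two cover all sampled pieces, and their root paths cost at most $\Delta$. There are at most $4s+1$ roots, and all root paths are standard.

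Lemma 1 now gives at most $c_0u$ paths whose union $C$ is an admissible cut. Say that one of these paths has *stage $i$* if the lemma takes it from $\Phi_i$. By property 1 and (S):

- a path of stage 3, 4, or 5 meets fewer than $\kappa$ strands;
- a path of stage 5 meets fewer than $\kappa$ out-pieces and fewer than $\kappa$ in-pieces.

### C.5. The Shared Set

We build a vertex set $K$ that both regions will pay for. Start with $Z'$ and the paths representing purchased arcs. For each path $P$ of the cut, add the following.

**Stage 1.** The path $P$ lies on the forward path of some forward-type $x\in\Lambda$. Add both paths of $x$, and add the strands counted in the Claim.

The two paths of $x$ form a walk through all of $P$, from the tail of $J^+(x)$ to the head of $J^-(x)$. Because $x$ is of forward type, both of these marks lie on the ear of $J^+(x)$ or on earlier ears. Every strand that meets $P$ and was not added belongs to a later ear.

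**Stage 2.** Proceed symmetrically.

**Stage 3.** Add a root path of $\Phi_3$ containing $P$, and all strands meeting $P$. If $P$ meets $X$ and its last vertex in $X$ is not a mark, also add the in-piece of that vertex.

**Stage 4.** Proceed symmetrically.

**Stage 5.** Add all objects meeting $P$.

The construction has two properties.

> **(K1)** Every $y\in X\cap C$ lies on a walk in $D[K]$ that starts and ends at marks.
>
> **(K2)** If $y\in C$ lies on a strand $J$ not contained in $K$, these two marks can be chosen on ears preceding the ear of $J$.

Property (K1) holds in each stage by construction. For (K2), the vertex $y$ must lie on a path of stage 1 or 2, since otherwise $J$ was added. The description of those stages supplies the two marks.

Each path of the cut adds cost $O((\kappa+B+s)\Delta)$. Including the purchased arcs and using $W=M\Delta$, we obtain

$$w'(K)=O\!\left(\frac{u(\kappa+B+s)}{M}+\frac{\ell s}{BM}\right)W=O\!\left(\frac{h\ln n}{u}\right)W\le\frac{\delta W}{2}.$$

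The last inequality holds when $c$ is large enough.

### C.6. The Two Solutions

Start with $X_i=K\cup(X\cap V_i)$. Delete every vertex that lies on no walk in $D[X_i]$ starting and ending in $Z'$. This deletes no mark and destroys no such walk.

*Property (a).* Marks survive, and terminals in $C$ survive by (K1). Consider an unmarked terminal in $V_i$ and the path to it from the mark of its out-piece. If this path avoids $C$, it lies in $X\cap V_i$. Otherwise, its portion after its last vertex $y$ in $C$ lies in $X\cap V_i$, and (K1) provides a path from a mark to $y$. The in-piece similarly provides a path to a mark. Hence the terminal survives.

*Property (b).* Let $H'$ be the digraph in (b), and consider an arc $(z,z')$ of an ear. It belongs to $H'$ if it is a link, a purchased arc, a strand contained in $K$, or a strand avoiding $C$.

Otherwise, let $y$ and $y'$ be the first and last vertices of its strand in $C$. The portion before $y$ lies in one $V_i$, and so does the portion after $y'$. By (K2), $H'$ has an arc from $z$ to a mark on an earlier ear. It also has an arc from a mark on an earlier ear to $z'$.

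Now use induction on the ears. Suppose all marks on earlier ears lie in the strong component of $o$ in $H'$. Going forward along the next ear shows that each of its marks is reachable from that component. Going backward shows that each reaches it. Thus $H'$ is strongly connected.

*Property (c).* The sets $Z'\setminus Z$, $(X\cap V_1)\setminus Z'$, and $(X\cap V_2)\setminus Z'$ are disjoint subsets of $X\setminus Z$. The left side of (c) is therefore at most $W+2w'(K)\le(1+\delta)W$. ∎

## Appendix D. Proof of Theorem 1

**Base case.** Feldman and Ruhl (2006) find a cheapest subgraph strongly connecting $p$ terminals, in any digraph with arc costs, in $n^{O(p)}$ time. To apply this, split each vertex into an arc carrying its cost, make the marks free, and add the links as free arcs. Planarity is not needed here.

At recursion depth $i$, we have $|T|\le(2/3)^in$ and $|Z|\le1+2iM$. The depth is thus at most $h$, and each base case takes $n^{O(\ell)}$ time. Every other call satisfies $|Z|+2M\le\ell$.

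**Feasibility.** Consider a recorded set $F_1\cup F_2$. Each link in $\rho(F_1)$ is realized by a path in $D[F_1]$. Hence $F_2$, which contains $Z'$, lies in one strong component of $D[F_1\cup F_2]$ together with $R$.

Links have both ends in $Z'$. Every vertex of $F_1$ is therefore reachable from $Z'$, and reaches $Z'$, within $D[F_1]$. So $F_1$ lies in the same component, and $F_1\cup F_2$ is a solution.

**Cost.** We show by backward induction on $i$ that a feasible call at depth $i$ returns a solution within a factor $(1+\delta)^{h-i}$ of its optimum. Base cases are exact.

Otherwise, apply Theorem 2 to an optimal solution $X$. In the digraph of (b), choose spanning arborescences out of and into $o$. Let $R_2$ be their arcs in $\rho(X_2)$. Then $|R_2|\le2|Z'|$, so the algorithm tries this choice of $Z'$, cut, and $R_2$.

By (a), $X_1$ is a solution of the first subproblem. Whatever solution $F_1$ is returned, the arcs $R\cup R_2\cup\rho(F_1)$ strongly connect $Z'$. Since $R_2\subseteq\rho(X_2)$, property (a) shows that $X_2$ is a solution of the second subproblem.

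By induction and (c), the recorded set costs at most

$$w(Z'\setminus Z)+(1+\delta)^{h-i-1}\big(w(X_1\setminus Z')+w(X_2\setminus Z')\big)\le(1+\delta)^{h-i}\,w(X\setminus Z).$$

Finally, $(1+\delta)^h\le e^{\varepsilon/2}\le1+\varepsilon$.

**Running time.** A call enumerates $n^{O(M)}$ mark sets, $n^{O(u)}$ cuts, and $n^{O(\ell)}$ link sets. The total is $n^{O(h\ell)}$ operations. Since $u=O(\log^3n/\varepsilon)$, we have $h\ell=O(h^2u^5)=O(\log^{17}n/\varepsilon^5)$. ∎

## Appendix E. Proof of Theorem 3

Subdivide arcs to move all costs to vertices, and let $o$ be the given root. Redefine a solution of $(T,Z,R)$ as a set $F\supseteq T\cup Z$ all of whose vertices are reachable from $o$ in $D[F]$ together with $R$.

Theorem 2 holds with (a) requiring only that each vertex of $X_i$ be reachable from $Z'$, and (b) requiring only that every mark be reachable from $o$. Its proof changes as follows.

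1. In C.1, use only $A^+$ and the out-pieces.
2. In C.2, add an arc $(z,o)$ to $H$ for each mark $z\ne o$, and treat these arcs as links when forming ears. Then $H$ is strongly connected. Since $o$ is never interior to an ear, an added arc can only be the last arc of its ear.
3. In C.3–C.5, omit in-pieces, backward paths, $\Phi_2$, and $\Phi_4$. Declare all of $\Lambda$ to be of forward type. The Claim and the cost bound are unchanged. Properties (K1) and (K2) now provide a path from a mark to $y$, with that mark on an earlier ear in (K2).
4. In C.6, keep the vertices reachable from $Z'$, and use only the forward half of each argument. Reaching the interior of an ear never requires its last arc, so the added arcs are never used.

Appendix D then applies with reachability from $o$ in place of strong connectivity. Choose $R_2$ from a single arborescence out of $o$. In the base case, add free arcs from all vertices to $o$ before applying the algorithm of Feldman and Ruhl.

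For node-weighted Steiner tree, replace each edge by two opposite arcs and choose any terminal as the root. ∎

## References

Adamaszek A, Wiese A (2013) Approximation schemes for maximum weight independent set of rectangles. *FOCS*.

Ben-Zwi O, Hermelin D, Lokshtanov D, Newman I (2011) Treewidth governs the complexity of target set selection. *Discrete Optimization* 8(1).

Berman P, Yaroslavtsev G (2012) Primal-dual approximation algorithms for node-weighted network design in planar graphs. *APPROX*.

Blaettchen P, Calmon AP, Hall G (2023) Traceability technology adoption in supply chain networks. Accepted by *Management Science*; arXiv:2104.14818.

Borradaile G, Klein P, Mathieu C (2009) An $O(n\log n)$ approximation scheme for Steiner tree in planar graphs. *ACM Transactions on Algorithms* 5(3).

Chekuri C, Pál M (2005) A recursive greedy algorithm for walks in directed graphs. *FOCS*.

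Chen N (2009) On the approximability of influence in social networks. *SIAM Journal on Discrete Mathematics* 23(3).

Cohen-Addad V, Colin de Verdière É, Klein PN, Mathieu C, Meierfrankenfeld D (2016) Approximating connectivity domination in weighted bounded-genus graphs. *STOC*.

Feldman J, Ruhl M (2006) The directed Steiner network problem is tractable for a constant number of terminals. *SIAM Journal on Computing* 36(2).

Friggstad Z, Mousavi R (2023) An $O(\log k)$-approximation for directed Steiner tree in planar graphs. *ICALP*.

Garey MR, Johnson DS, Stockmeyer L (1976) Some simplified NP-complete graph problems. *Theoretical Computer Science* 1(3).

Goemans MX, Williamson DP (1998) Primal-dual approximation algorithms for feedback problems in planar graphs. *Combinatorica* 18(1).

Lipton RJ, Tarjan RE (1979) A separator theorem for planar graphs. *SIAM Journal on Applied Mathematics* 36(2).

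Marx D, Pilipczuk M (2015) Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. *ESA*.

Miller GL, Peng R, Xu SC (2013) Parallel graph decompositions using random shifts. *SPAA*.

OpenAI (2026) Constant-factor hardness of directed feedback vertex set. Preprint, github.com/openai/math.

Pilipczuk M, van Leeuwen EJ, Wiese A (2018) Quasi-polynomial time approximation schemes for packing and covering problems in planar graphs. *ESA*.

Robertson N, Seymour PD (1986) Graph minors II: Algorithmic aspects of tree-width. *Journal of Algorithms* 7(3).

Svensson O (2013) Hardness of vertex deletion and project scheduling. *Theory of Computing* 9.

Thorup M (2004) Compact oracles for reachability and approximate distances in planar digraphs. *Journal of the ACM* 51(6).
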